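\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\q}{\mathfrak q}
\newcommand{\dd}{\mathfrak d}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On Alexander polynomials of links with two components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Fox's problem of deciding which Laurent polynomials are Alexander polynomials of links. For two components we obtain a necessary and sufficient condition. When the polynomial defines a regular arithmetic surface, the condition says that one divisor class on that surface is a norm. We deduce that the Torres conditions are not sufficient for linking number two, the case left open by Levine, Bailey, Hillman and Platt. We also give a family of polynomials which belong to links exactly when certain curves of genus one have rational points. The Hasse principle fails in this family, so link polynomials cannot be characterized by finitely many congruences and inequalities, even in bounded degree.\\
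\\
{\it Mathematics Subject Classification 2020:} Primary 57K14, 57K10; Secondary 11E39, 14G12.
\end{abstract}

\section{Introduction}

By a theorem of Seifert \cite{Se}, an integral Laurent polynomial is the Alexander polynomial of a knot if and only if, up to units, it is symmetric and takes the value $1$ at $1$. For links, Torres \cite{To} found in 1953 a symmetry condition and a relation with the polynomials of the sublinks. The characterization of link polynomials appears in Fox's list of problems \cite{Fo}, and it has remained open even for two components.

For two components, the known results depend on the linking number $\ell$. The Torres conditions are sufficient for $\ell=\pm1$ (Levine \cite{L2}) and for $\ell=0$ (Bailey \cite{Ba}). Bailey also settled the case of unknotted components with $\ell=\pm2$, and he described all link polynomials as determinants of certain matrices of unbounded size. In 1981 Hillman \cite{H1} showed that the Torres conditions are not sufficient for $\ell=6$, by means of a norm condition on cyclotomic integers. Platt \cite{Pl} then gave counterexamples for every $|\ell|\geq3$. As far as we know, the case $\ell=\pm2$ has not been decided, and Bailey's matrices have remained the only necessary and sufficient condition for $|\ell|\geq2$.

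Cattabriga, Manfredi and Mulazzani \cite{CMM} study a link in a lens space by evaluating its Alexander--Fox matrix at the characters of the torsion of the first homology group. For a link in $\mathbf S^3$ with an unknotted component, their twisted polynomials are the specializations of one of Bailey's determinants (Remark~\ref{lens}). Here we examine the Alexander module at all the characters where the polynomial vanishes, in every characteristic. The characters coming from torsion cut out a divisor on this zero set, and the obstruction to finding a link lies in the class of that divisor.

In Section 2 we recall the results of Torres and Bailey. In Section 3 we show that the linking forms we need are presented by Hermitian matrices. Section 4 contains the characterization of the polynomials of links with two components (Theorem~\ref{main}) and its translation into divisor classes (Corollary~\ref{class}). In Section 5 we prove that
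$$1+y-y^2-xy+xy^2+xy^3$$
satisfies the Torres conditions with $\ell=2$ but belongs to no link. Thus these conditions are sufficient exactly when $|\ell|\leq1$. In Section 6 we put $X=x+x^{-1}-2$ and $Y=y+y^{-1}-2$, and we prove that
$$X+Y+3-nXY(Y+3)$$
is a link polynomial if and only if the equation $z^2=r^2s^2+4n(r^2-rs+s^2)^2$ has a nonzero integer solution (Theorem~\ref{curves}). For $n=19$ the equation has nonzero real and $p$-adic solutions for all $p$, but no nonzero integer solution.

Our criterion is not an algorithm. Theorem~\ref{curves} shows that an algorithm would have to decide the existence of rational points on these curves. For three or more components we obtain the same Diophantine phenomenon (Remark~\ref{more}), but no characterization.

%=====================================================================

\section{Link polynomials}

Let $\Lambda=\Z[x^{\pm1},y^{\pm1}]$, with quotient field $\Omega$ and conjugation $\bar x=x^{-1}$, $\bar y=y^{-1}$. The ring $\Lambda$ is regular and factorial, and its maximal ideals have height three. We write $\doteq$ for equality up to units and $*$ for the conjugate transpose. An element is \emph{symmetric} if it equals its conjugate.

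Let $S$ be the set of symmetric $f\in\Lambda$ with $f(1,1)=\pm1$. If $f(1,1)=\pm1$ and $\bar f\doteq f$, then $f$ is a unit times an element of $S$. Indeed $\bar f=x^iy^jf$, and $i,j$ are even because otherwise $f(1,1)$ would be even. We will also use the following elementary fact.
\begin{itemize}
\item[$(\ast)$] If an involution $\tau$ permutes a basis of a free abelian group, then every $k$ with $\tau k=-k$ has the form $k_1-\tau k_1$.
\end{itemize}
For example, every symmetric element of $\Omega/\Lambda$ lifts to a symmetric element of $\Omega$.

We call $\Delta\in\Lambda$ a \emph{link polynomial} if, up to units, it is the Alexander polynomial of an oriented link with two components in $\mathbf S^3$. The linking number is then $\pm\Delta(1,1)$, and its sign is changed by taking the mirror image. From now on $\ell=|\Delta(1,1)|\geq2$. Put $\nu_j(z)=(z^j-1)/(z-1)$ and
$$a=\nu_\ell(xy),\qquad c=(x-1)(y-1)\,\nu_{\ell-1}(xy).$$
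These two polynomials have no common factor. The \emph{Torres conditions} require that, after multiplication by a unit,
\begin{equation}\label{torres}
\bar\Delta=(xy)^{1-\ell}\Delta,\qquad \Delta(x,1)=\nu_\ell(x)\Delta_1(x),\qquad \Delta(1,y)=\nu_\ell(y)\Delta_2(y),
\end{equation}
where $\Delta_1,\Delta_2$ are symmetric and $\Delta_1(1)=\Delta_2(1)=1$. Both $a$ and $c$ satisfy the first of these equations.

\begin{lem}[\cite{Ba}]\label{AB}
If $\Delta$ satisfies \eqref{torres}, then $\Delta=aA-cB$ with $A\in S$ and $B$ symmetric.
\end{lem}

\begin{proof}
We have $\Delta=a\Delta_1\Delta_2+(x-1)(y-1)h$ for some $h\in\Lambda$. Put $z=xy$, multiply the last term by
$1=z^{2-\ell}\big(\nu_{\ell-1}(z)^2-\nu_\ell(z)\nu_{\ell-2}(z)\big)$, and collect the multiples of $a$ and of $c$. The two coefficients are symmetric because $\bar h=z^{2-\ell}h$.
\end{proof}

The topological input of the paper is the following form of Bailey's theorem.

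\begin{teo}[\cite{Ba}, see also \cite{H1,H2}]\label{bailey}
The polynomial $\Delta$ is a link polynomial if and only if
$$\Delta\doteq\det\begin{pmatrix}a&c\,\beta\\ \beta^*&H\end{pmatrix}=\det H\cdot\big(a-c\,\beta H^{-1}\beta^*\big)$$
for some row $\beta$ and some Hermitian matrix $H$ over $\Lambda$ with $\det H\in S$.
\end{teo}

In Bailey's statement $H(1,1)$ is diagonal with entries $\pm1$. This gives the same polynomials. Indeed, after adding the block $\mathrm{diag}(1,-1)$ to $H$ and two zeros to $\beta$, the unimodular form $H(1,1)$ is odd and indefinite, so an integral change of basis makes it diagonal. The sign of $c$ is also irrelevant, since $H$ can be replaced by $-H$.

\begin{oss}\label{lens}
Suppose that the first component is unknotted. Surgery on it with coefficient $\ell$ turns the second component into a knot in a lens space. The complement of this knot has first homology $\Z\oplus\Z_\ell$, with torsion generated by $xy$. Let $\sigma$ be the character with $\sigma(xy)=\zeta\neq1$. By \cite{CMM} the twisted polynomial $\Delta^\sigma$ equals the Reidemeister torsion, so the surgery formula for torsion gives
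$$\Delta^\sigma\doteq\frac{\Delta(\zeta y^{-1},y)}{\zeta y^{-1}-1}\doteq(y-1)\,B(\zeta y^{-1},y).$$
Thus $B$ interpolates the twisted polynomials. The complex points of the locus $a=c=0$ are the torsion characters $(\zeta,1)$ and $(1,\zeta)$.
\end{oss}

%=====================================================================

\section{Linking forms}

In this section we replace Hermitian matrices by data that can be examined one prime at a time.

Let $\Gamma$ be $\Lambda$ or its localization at a self-conjugate prime ideal. Let $M$ be a finitely generated torsion $\Gamma$-module. Its \emph{order} $|M|$ is the product, over the prime elements $\pi$, of $\pi$ raised to the length of $M_{(\pi)}$. We denote by $M^\vee$ the module of conjugate-linear maps $M\to\Omega/\Gamma$, which is the conjugate of $\mathrm{Ext}^1(M,\Gamma)$. We need three standard facts.
\begin{enumerate}
\item[i)] The associated primes of $\Omega/\Gamma$ have height one. Hence the same holds for $M^\vee$, and $M^\vee=0$ if $|M|\doteq1$.
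\item[ii)] Let $\Gamma=\Lambda_\q$ with $\q$ of height two. If $M'\subset M$ and the associated primes of $M/M'$ have height one, then $M^\vee\to M'^\vee$ is onto, since $\mathrm{Ext}^2(M/M',\Gamma)=0$.
\item[iii)] Let $\Gamma=\Lambda$, and let $A\neq0$ annihilate $M$. Then $M^\vee$ is the conjugate of $\mathrm{Hom}(M,\Lambda/(A))$. So it has depth two at each maximal ideal of its support, and projective dimension at most one.
\end{enumerate}
Finitely generated projective $\Lambda$-modules are free \cite{Sw}. Therefore a torsion module $M$ of projective dimension at most one has a square presentation matrix, of determinant $|M|$ up to units, on any finite set of generators.

A \emph{linking form} is a module $M$ as above with a Hermitian pairing $\lambda:M\times M\to\Omega/\Gamma$, linear in the first variable, whose adjoint $M\to M^\vee$ is injective. It is \emph{nonsingular} if the adjoint is bijective. An \emph{$S$-form} is a nonsingular linking form over $\Lambda$ annihilated by an element of $S$. By iii), it has projective dimension at most one.

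A Hermitian matrix $H$ with $\det H\in S$ defines the $S$-form
$$\partial H=\Lambda^n/\Lambda^nH,\qquad\lambda(u,v)=uH^{-1}v^*.$$
We call such a form a \emph{boundary}.

\begin{prop}\label{boundary}
Every $S$-form is isomorphic to a boundary.
\end{prop}

\begin{proof}
An $S$-form $M$ is \emph{metabolic} if it has a submodule $K=K^\perp$ of projective dimension at most one such that $\lambda$ identifies $M/K$ with $K^\vee$. Let $\mathcal W$ be the Witt group of $S$-forms modulo metabolic ones.

We first show that a metabolic form is a boundary. Write $K=\Lambda^n/\Lambda^nP$, with generators $k_i$, and choose $m_j\in M$ with $\lambda(k_i,m_j)=(P^{-1})_{ij}$. The elements $k_i,m_j$ generate $M$. By $(\ast)$, their Gram matrix lifts to a Hermitian matrix over $\Omega$ of the form
$$G=\begin{pmatrix}0&P^{-1}\\(P^{-1})^*&N\end{pmatrix}.$$
The relations among these generators are the rows $u\in\Lambda^{2n}$ for which $uG$ is integral. They form a module $\Lambda^{2n}W$ with $\det W\doteq|M|\doteq\det P\cdot\overline{\det P}$. So $WG$ is integral and has unit determinant. It follows that $G^{-1}$ is integral and $M\cong\partial(G^{-1})$.

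Next we show that, if $M\oplus M'$ and $M'$ are boundaries, then so is $M$. We have $M\oplus M'\oplus(-M')=\partial H$ for some $H$. Let $K$ be the diagonal of $M'\oplus(-M')$, and let $V\subset\Lambda^n$ be its preimage. The module $V$ is free, because $\Lambda^n/V\cong M\oplus M'$ has projective dimension at most one. The pairing $uH^{-1}v^*$ is integral on $V$, and the dual lattice of $V$ is the preimage of $K^\perp$. Hence the Gram matrix of $V$ has boundary $K^\perp/K\cong M$.

Thus the property of being a boundary depends only on the Witt class, and the boundaries form a subgroup of $\mathcal W$.

Every $f\in S$ has odd constant term, so $f=1-u-\bar u$ for some $u\in\Lambda$. Consequently the Tate cohomology of conjugation on $S^{-1}\Lambda/\Lambda$ vanishes. An $S$-form annihilated by $f$ therefore has a unique split quadratic refinement, namely $v\mapsto u\lambda(v,v)$, and $\mathcal W$ is the Witt group of nonsingular split quadratic linking forms over $(\Lambda,S)$. The localization sequence of quadratic $L$-theory \cite[Chapter 3]{Ra} gives an exact sequence
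$$L_0(S^{-1}\Lambda)\longrightarrow\mathcal W\longrightarrow L_3(\Lambda),$$
in which the image $\mathcal W_0$ of the first map consists of the classes $\partial(U+U^*)$. By \cite{Sh},
$$L_3(\Lambda)\cong L_3(\Z)\oplus L_2(\Z)^2\oplus L_1(\Z)\cong(\Z_2)^2 .$$
Decorations play no role here, since $\Z^2$ has trivial Whitehead group and trivial reduced projective class group. So $\mathcal W_0$ has index at most four.

Evaluating the order at $(-1,1)$ and at $(1,-1)$ defines a homomorphism
$$\epsilon:\mathcal W\to\big(\Z_8^\times/\{\pm1\}\big)^2,$$
because a metabolic form has order $g\bar g$, and odd squares are $1$ modulo $8$. The matrices $U(\pm1,\pm1)$ all define the same quadratic form modulo $2$. Its Arf invariant vanishes if and only if the corresponding value of $\det(U+U^*)$ is $\pm1$ modulo $8$ (see \cite{L1}). This holds at $(1,1)$, so $\epsilon$ is trivial on $\mathcal W_0$.

Finally, $\epsilon$ sends the boundaries of the $1\times1$ matrices $(x-1+x^{-1})$ and $(y-1+y^{-1})$ to generators of its target, which has order four. Hence $\mathcal W_0=\ker\epsilon$, and the boundaries generate $\mathcal W$.
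\end{proof}

By a \emph{pair} $(A,B)$ we mean an element $A\in S$ and a symmetric element $B\in\Lambda$ with no common prime factor. A pair defines the linking form $\langle B/A\rangle$ on $\Lambda/(A)$, with $\lambda(u,v)=u\bar vB/A$. Consider an orthogonal sum
$$L=\langle B_0/A_0\rangle\oplus\cdots\oplus\langle B_k/A_k\rangle .$$
We say that $L$ is \emph{unramified} if, for every self-conjugate prime $\q$ of height two, $L_\q$ is contained in a nonsingular linking form over $\Lambda_\q$ of the same order. We have $L^\vee/L\cong\bigoplus\Lambda/(A_i,B_i)$, and all the associated primes of this module have height two. Only these finitely many primes impose a condition.

If $L\subset M\subset L^\vee$, the restriction $M^\vee\to L^\vee$ is injective by i). We denote its image by $M^\#$. Then $L^\#=L^\vee$ and $(L^\vee)^\#=L$, and the localization $(M^\#)_\q$ depends only on $M_{\bar\q}$.

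If $M^\#=M$, we obtain a nonsingular pairing on $M$ which extends $\lambda$. It is Hermitian, because by i) a pairing on $M$ is determined by its restriction to $L$. Conversely, a nonsingular form containing $L$ and having the same order embeds in $L^\vee$ as a submodule with $M^\#=M$. The same statements hold over $\Lambda_\q$.

\begin{lem}\label{patch}
If $L$ is unramified, then it is contained in an $S$-form of order $A_0\cdots A_k$.
\end{lem}

\begin{proof}
For each associated prime $\q$ of $L^\vee/L$ we choose a module $M(\q)$ between $L_\q$ and $(L^\vee)_\q$. If $\q=\bar\q$, we choose it with $M(\q)^\#=M(\q)$. For two distinct conjugate primes, we take the localization of $L$ at one of them and the localization of $L^\vee$ at the other.

Let $M$ consist of the elements of $L^\vee$ whose image lies in $M(\q)$ for each of these primes. Then $M_\q=M(\q)$, so $M$ and $M^\#$ agree at every prime of height two. The associated primes of $L^\vee/M$ have height two by construction. The same is true of $L^\vee/M^\#$, since it is a quotient of $L^\vee/L$ and has positive depth at maximal ideals by iii). Hence $M=M^\#$.
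\end{proof}

For a single pair the condition is easy to state. We call the length of $\Lambda_\q/(A,B)$ the \emph{multiplicity} of the pair at $\q$.

\begin{lem}\label{single}
The form $\langle B/A\rangle$ is unramified if and only if, for every self-conjugate prime $\q$ of height two, the ring $\Lambda_\q/(A,B)$ has an ideal equal to the annihilator of its conjugate. Such an ideal can exist only if the multiplicity at $\q$ is even. If the ring is a quotient of a discrete valuation ring, even multiplicity is also sufficient.
\end{lem}

\begin{proof}
Identify $L^\vee$ with $\Lambda/(A)$, so that $L$ becomes $(A,B)/(A)$. The element $u\in\Lambda/(A)$ is then the functional $Bv\mapsto u\bar v/A$. For an ideal $J\supset(A,B)$, this functional extends to $J/(A)$ if and only if $u\bar J\subset(A,B)$. This proves the first assertion.

The ring $\Lambda_\q/(A,B)$ is Artinian and Gorenstein, so the lengths of an ideal and of its annihilator add up to the multiplicity. This proves the second assertion. If the ring is a quotient of a discrete valuation ring and has length $2e$, we take the $e$-th power of its maximal ideal.
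\end{proof}

%=====================================================================

\section{Characterization}

In this section we determine the link polynomials. Recall that $a$ and $c$ depend only on $\ell=|\Delta(1,1)|\geq2$.

\begin{teo}\label{main}
The polynomial $\Delta$ is a link polynomial if and only if there are pairs $(A_0,B_0),\ldots,(A_k,B_k)$ such that
$$\Delta\doteq(aA_0-cB_0)\,A_1\cdots A_k$$
and $\langle B_0/A_0\rangle\oplus\cdots\oplus\langle B_k/A_k\rangle$ is unramified.
\end{teo}

\begin{proof}
Suppose that such pairs exist. By Lemma~\ref{patch} and Proposition~\ref{boundary}, their sum is contained in a form $\partial H$ with $\det H=\pm A_0\cdots A_k$. Let the row $\beta$ represent the generator of the first summand. Then $\beta H^{-1}\beta^*=B_0/A_0-h$ with $h\in\Lambda$ symmetric. Add to $H$ the unimodular block
$\left(\begin{smallmatrix}h&1\\1&0\end{smallmatrix}\right)^{-1}$
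and replace $\beta$ by $(\beta,1,0)$. Now $\beta H^{-1}\beta^*=B_0/A_0$, and $\Delta$ is a link polynomial by Theorem~\ref{bailey}.

Conversely, take $H$ and $\beta$ as in Theorem~\ref{bailey}. Put $A=\det H$ and $M=\partial H$, and let $e\in M$ be the class of $\beta$. Writing $\beta H^{-1}\beta^*$ in lowest terms as $B_0/A_0$, we obtain a pair with
$$\Delta\doteq(aA_0-cB_0)\,A/A_0 .$$

The submodule $K=\Lambda A_0e$ is orthogonal to $e$, and so to itself. Hence $N=K^\perp/K^{\perp\perp}$ is a linking form whose order divides $A$. The class $e_0$ of $e$ generates a copy of $\langle B_0/A_0\rangle$ in $N$.

The form $N_\q$ is nonsingular at each self-conjugate prime $\q$ of height two. Indeed, $M/K^\perp$ embeds in $K^\vee$, so by i) and ii) every functional on $K^\perp_\q$ is represented by an element of $M_\q$. If the functional vanishes on $K_\q^{\perp\perp}$, that element lies in $K_\q^\perp$.

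Let $\Lambda'$ be obtained from $\Lambda$ by inverting all the elements prime to $A$. It is a principal ideal domain containing $\Q$. The form $N\otimes\Lambda'$ is nonsingular, and $\Lambda'e_0$ is an orthogonal summand. Its complement is an orthogonal sum of cyclic forms, by the following usual argument. Let $\pi^j$ be the exponent of the $\pi$-primary part, with $\pi$ chosen symmetric if $\bar\pi\doteq\pi$. Take $v,w$ in the $\pi$-primary and $\bar\pi$-primary parts with $\lambda(v,w)=\pi^{-j}$. One of $v$, $w$, $v+w$ generates a nonzero nonsingular subform, which splits off, and we continue by induction.

The module $N$ embeds in $N\otimes\Lambda'$, and $A^{-1}\Lambda/\Lambda$ embeds in $\Omega/\Lambda'$. So, after clearing denominators, we get orthogonal elements $e_0,\ldots,e_{k-1}$ of $N$ which generate a subform $\bigoplus_{i<k}\langle B_i/A_i\rangle$ of order $|N|$. This subform is unramified, since each $N_\q$ is nonsingular. To conclude, add the nonsingular summand $\langle1/A_k\rangle$ with $A_k=A/(A_0\cdots A_{k-1})$.
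\end{proof}

Pairs with $i\geq1$ and $A_i=\pm1$ can be omitted, and $aA_0-cB_0$ is not a unit. So $k$ can be taken smaller than the number of prime factors of $\Delta$, counted with multiplicity. In particular, if $\Delta$ is irreducible, one pair is enough and Lemma~\ref{single} applies.

Suppose now that $R=\Lambda/(\Delta)$ is a normal domain, with quotient field $F$, and that $\Delta$ satisfies \eqref{torres}. Conjugation acts on $R$ and on its Weil divisors. A divisor is a \emph{norm} if it has the form $C+\bar C$. A self-conjugate divisor is a norm exactly when each self-conjugate prime appears in it with even coefficient.

Any expression $\Delta\doteq aA-cB$ with $A\in S$ and $B$ symmetric gives a pair. Indeed, a common prime factor of $A$ and $B$ would be $\Delta$, and $\Delta$ does not divide $A$ because $A(1,1)=\pm1$.

\begin{cor}\label{parity}
If $R$ is a normal domain, then $\Delta$ is a link polynomial if and only if $\Delta\doteq aA-cB$ for a pair such that the divisor of the ideal $(A,B)R$ is a norm.
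\end{cor}

\begin{proof}
If $\q\supset(A,B)$ has height two, then $\Lambda_\q/(A,B)$ is a quotient of the discrete valuation ring $R_\q$. Apply Theorem~\ref{main} and Lemma~\ref{single}.
\end{proof}

We can also remove the choice of the pair. Let $\dd=(a,c)R$ be the ideal of the torsion characters of Remark~\ref{lens}.

\begin{cor}\label{class}
Let $R$ be a normal domain which is regular at the maximal ideals containing $\dd$. Fix any expression $\Delta=aA-cB$ as in Lemma~\ref{AB}, and let $Z$ be the divisor of $(A,B)R$. Then $\Delta$ is a link polynomial if and only if $Z+\dv g$ is a norm for some symmetric $g\in F^\times$ which is a quotient of two elements of $1+\dd$.
\end{cor}

\begin{proof}
No prime factor of $c$ takes the value $\pm\ell$ at $(1,1)$, so $c\neq0$ in $R$. Put $\varphi=A/c\in F$. Then $B=a\varphi$ and $(A,B)R=\varphi\dd$. Moreover $\varphi\dd+\dd=R$, because a maximal ideal of $\Lambda$ containing $a,c,A,B$ would contain $\Delta$ in its square.

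Let $(A',B')$ be a pair as in Corollary~\ref{parity}. By the symmetry in \eqref{torres} we have $aA'-cB'=\pm\Delta$, and we may assume that the sign is positive. Then $(A',B')=(A+ch,B+ah)$ with $h\in\Lambda$. In $F$ this equals $(gA,gB)$, where $g=A'/A=1+h/\varphi$ is symmetric. Thus $Z+\dv g$ is a norm. If we choose $g_2\in\varphi\dd\cap(1+\dd)$, then $gg_2\in1+\dd$, so $g$ has the required form.

Conversely, let $g=g_1/g_2$ be as in the statement. Multiplying by $g_2\bar g_2$, we may assume $g\in1+\dd$. Then $h=(g-1)\varphi$ belongs to $R$ and is fixed by the involution $\tau(u)=(xy)^{1-\ell}\bar u$. This involution permutes the basis $\{x^iy^j\Delta\}$ of $\Delta\Lambda$. By $(\ast)$, $h$ has a $\tau$-invariant lift to $\Lambda$, which we still call $h$. Now $(A+ch,B+ah)$ is a pair with divisor $Z+\dv g$, and Corollary~\ref{parity} applies.
\end{proof}

The idea of extracting a norm from Bailey's matrices is due to Hillman \cite{H1}, who used it at a root of unity. The condition in Lemma~\ref{single} is a Hermitian analogue of self-linkage, whose relation with symmetric matrices is studied in \cite{KU}. For the classical correspondence between determinantal representations and sheaves on a hypersurface, see \cite{Be}.

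%=====================================================================

\section{Linking number two}

In this section we decide the remaining case of the sufficiency of the Torres conditions.

\begin{teo}\label{two}
The polynomial $1+y-y^2-xy+xy^2+xy^3$ satisfies the Torres conditions with $\ell=2$, and it is not a link polynomial.
\end{teo}

\begin{proof}
Let $\Delta$ be the given polynomial divided by $y$. Put $P=y^{-1}+1-y$, $A_0=y-1+y^{-1}$ and $B_0=-2$. Then
$$\Delta=P+xy\bar P=aA_0-cB_0 ,$$
and \eqref{torres} holds with $\Delta_1=1$ and $\Delta_2=A_0$. The elements $P$ and $\bar P$ are distinct primes of $\Z[y^{\pm1}]$. So $\Delta$ is irreducible and $F=\Q(y)$, with conjugation $y\mapsto y^{-1}$.

Since $P+\bar P=2$, the ideal $\m=(P,\bar P)$ of $\Z[y^{\pm1}]$ equals $(A_0,B_0)$. It is a self-conjugate maximal ideal, with residue field $\mathbb F_4$. The scheme $\mathrm{Spec}\,R$ is the blow-up of $\mathrm{Spec}\,\Z[y^{\pm1}]$ at $\m$, with the strict transforms of $P=0$ and $\bar P=0$ removed. Hence $R$ is regular. Its prime divisors are the exceptional divisor $E$, which is self-conjugate, and the strict transforms of the primes of $\Z[y^{\pm1}]$ other than $P$ and $\bar P$. The divisor of $(A_0,B_0)R=\m R$ is $E$.

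Suppose that $\Delta$ is a link polynomial, and take $(A,B)$ as in Corollary~\ref{parity}. In $F$ we have $aA=cB$ and $aA_0=cB_0$. So $(A,B)=(gA_0,gB_0)$ for a symmetric $g\in\Q(y)^\times$, and $E+\dv g$ is a norm.

In particular, $g$ has even order at every self-conjugate prime element of $\Z[y^{\pm1}]$. Being symmetric, it has equal orders at conjugate primes. By unique factorization, $g$ is a unit of $\Z[y^{\pm1}]$ times $w\bar w$ for some $w\in\Q(y)$. Then the coefficient of $E$ in $E+\dv g$ is $1+2\ord_Ew$. It is odd, which is a contradiction.
\end{proof}

The one-variable fact behind this example is that $2$ is not a norm modulo $y-1+y^{-1}$. It also appears in Kawauchi's work on crossing changes \cite{Ka}. Together with the results of Levine, Bailey, Hillman and Platt recalled in the introduction, Theorem~\ref{two} gives the following statement.

\begin{cor}
The Torres conditions characterize the Alexander polynomials of the two-component links with a given linking number if and only if that number is $0$ or $\pm1$.
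\end{cor}

%=====================================================================

\section{Curves of genus one}

In this section $\ell=3$, and $\omega$ is a primitive cube root of unity. We first simplify Corollary~\ref{class}. Let $D_1$ and $D_2$ be the prime divisors $(y-1,\,x^2+x+1)$ and $(x-1,\,y^2+y+1)$ of $R$.

\begin{lem}\label{three}
Let $\ell=3$, and let $R$ be as in Corollary~\ref{class}. Then $\Delta$ is a link polynomial if and only if $D_1+D_2+\dv f$ is a norm for some symmetric $f\in F^\times$.
\end{lem}

\begin{proof}
Sending $xy$ to $\omega$, we find
$$R/\dd=\Z[\omega][x]/\big((x-1)(x-\omega)\big)=\{(u,v)\in\Z[\omega]^2\mid u\equiv v \bmod (1-\omega)\}.$$
Conjugation acts on both coordinates as complex conjugation. So the divisor of $\dd$ is $D_1+D_2$, and the only symmetric units of $R/\dd$ are $\pm1$. Also $\mathrm{Pic}(R/\dd)=0$ by the Mayer--Vietoris sequence, because $\Z[\omega]$ is principal and its units map onto $\mathbb F_3^\times$.

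The element $\psi=xy\varphi$ is symmetric, and $Z=D_1+D_2+\dv\psi$. Thus the condition is necessary by Corollary~\ref{class}.

Conversely, let $D_1+D_2+\dv f=C+\bar C$. The fractional ideal $I$ of the elements $w$ with $C+\dv w\geq0$ is principal at each maximal ideal containing $\dd$, since $R$ is regular there. So $I/\dd I$ is an invertible $R/\dd$-module, and it is generated by some $w\in I$. The support of $C+\dv w$ does not meet the zero set of $\dd$, and neither does the support of $Z$.

Put $g=fw\bar w/\psi$. Then $Z+\dv g$ is the norm of $C+\dv w$. Hence $g$ is a unit at every maximal ideal containing $\dd$, that is, a unit of $(1+\dd)^{-1}R$. Its class in $R/\dd$ is a symmetric unit, so it is $\pm1$. Corollary~\ref{class} applies to $\pm g$.
\end{proof}

Put $X=x+x^{-1}-2$, $Y=y+y^{-1}-2$ and $T=Y+3$. For $n\in\Z$ let
$$\Theta_n=X+Y+3-nXY(Y+3).$$
The polynomial $xy\Theta_n$ satisfies \eqref{torres} with $\ell=3$ and $\Delta_1=\Delta_2=1$.

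\begin{teo}\label{curves}
The polynomial $\Theta_n$ is a link polynomial if and only if the equation
\begin{equation}\label{quartic}
z^2=r^2s^2+4n(r^2-rs+s^2)^2
\end{equation}
has an integer solution with $(r,s)\neq(0,0)$.
\end{teo}

\begin{proof}
We divide the proof into four steps.

\smallskip
\emph{Step 1: the ring $R$.}
Put $m=1-nYT$, so that $\Theta_n=T+Xm$. Since $m(1-nXY)=1-nY\Theta_n$, the element $m$ is a unit of $R$, and
$$R=\Z[y^{\pm1},m^{-1}][x]\big/\big(x^2-(2-T/m)x+1\big).$$
In $R$ we have
$$d:=Y(Y+4)=(y-y^{-1})^2,\qquad \delta:=T(T-4m)=m^2(x-x^{-1})^2 .$$
The polynomial $T-4m=4nY^2+(12n+1)Y-1$ has discriminant $(4n+1)(36n+1)\neq0$. At $Y=0,-3,-4$ it takes the nonzero values $-1,-4,16n-5$. So $d$ and $\delta$ are squarefree and coprime in $\Q[Y]$, and $T-4m$ is squarefree in $\Z[y^{\pm1}]$.

The quadratic polynomial defining $R$ has no root in $\Q(y)$, nor in $\mathbb F_p(y)$ for $p\neq3$. Indeed, a root $x$ would give $T/m=-(x-1)^2/x$, whose zeros have even order, while the zeros of $T$ are simple. It has no root in $\mathbb F_3(y)$ either, because $\delta\equiv Y(nY^2+Y-1)$ is not a square there. If $3\nmid n$ it has a triple pole, and if $3\mid n$ it equals $(y-1)^2(y^2+1)/y^2$. Hence $R$ is a domain, and $pR$ is prime for every prime number $p$.

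We have $R/(x-1)\cong R/(y-1)\cong\Z[\omega]$. So $R$ is regular where $x=1$ or $y=1$, and in particular along $\dd$. Where $x^2\neq1$, it is \'etale over $\Z[y^{\pm1}]$. Finally $R/(x+1)=\Z[y^{\pm1}]/(T-4m)$ is reduced. Thus the hypersurface $R$ is regular in codimension one, and so it is normal. Lemma~\ref{three} applies.

The parity of $f$ along the primes $pR$ can be corrected by multiplying $f$ by a rational number. The other prime divisors of $R$ are the places of $F/\Q$ at which $x$ and $y$ are units, and they include all the self-conjugate places. Call a symmetric $f\in F^\times$ \emph{good} if $D_1$ and $D_2$ are exactly the self-conjugate places of $F/\Q$ where it has odd order. We have shown that $\Theta_n$ is a link polynomial if and only if a good element exists.

\smallskip
\emph{Step 2: a quaternion algebra.}
Let $k=\Q(Y)$. We claim that a good element exists if and only if $k(\sqrt\delta)$ splits the quaternion algebra $\mathcal H=(-3,YT)$ over $k$.

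We use the theorem of Faddeev that a Brauer class over $k$ with trivial residues at all irreducible polynomials comes from $\Q$ (see \cite[Section 6.4]{GS}). Such a class is trivial if it splits over $\Q((Y^{-1}))$. Therefore $\mathcal H$ is the only quaternion algebra over $k$ that splits over $\Q((Y^{-1}))$, has residue $-3$ at $Y$ and at $T$, and is unramified at all the other irreducible polynomials. For example, $\mathcal H\cong(d,-T)$.

We have $F=k(\sqrt d,\sqrt\delta)$, and the symmetric elements form the field $F_0=k(\sqrt{d\delta})$. The extension $F/F_0$ is unramified, because $d$ and $\delta$ are coprime and $d$ is a square in $\Q((Y^{-1}))$. So the self-conjugate places of $F$ correspond to the places of $F_0$ which are inert in $F$. None of them lies over $Y=\infty$.

Let $f\in F_0^\times$ have norm $g\in k$. The algebra $(d\delta,g)$ splits, so we can put $\mathcal H_f=(d,g)\cong(\delta,g)$. For an irreducible $\pi\in\Q[Y]$ there are the following cases.
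\begin{itemize}
\item[--] If $\pi\mid d\delta$, there is one place of $F_0$ over $\pi$, and the order of $f$ there is $\ord_\pi g$. The place is inert exactly when the one of $d,\delta$ which is prime to $\pi$ is not a square modulo $\pi$. So $\mathcal H_f$ ramifies at $\pi$ if and only if the place is inert and $f$ has odd order there.
\item[--] If $\pi\nmid d\delta$ and $d\delta$ is not a square modulo $\pi$, there is one place over $\pi$. Then $\ord_\pi g$ is even, and $\mathcal H_f$ is unramified at $\pi$.
\item[--] If $\pi\nmid d\delta$ and both $d\delta$ and $d$ are squares modulo $\pi$, there is no inert place over $\pi$, and $\mathcal H_f$ is unramified at $\pi$.
\item[--] If $\pi\nmid d\delta$, and $d\delta$ is a square modulo $\pi$ while $d$ is not, there are two inert places over $\pi$. The algebra $\mathcal H_f$ is unramified at $\pi$ if and only if the two orders of $f$ have the same parity.
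\end{itemize}
In the last three cases, multiplication by $\pi$ changes the parity of $f$ at each place over $\pi$ and at no other inert place. The places $D_1$ and $D_2$ lie over $Y$ and $T$, and $\delta(0)=d(-3)=-3$. Moreover $\mathcal H_f$ splits over $\Q((Y^{-1}))$. It follows that $f$ has a good multiple by an element of $k^\times$ if and only if $\mathcal H_f\cong\mathcal H$.

If $\mathcal H_f\cong\mathcal H$, then $k(\sqrt\delta)$ splits $\mathcal H$. Conversely, if $k(\sqrt\delta)$ splits $\mathcal H$, then $(d,-T)\cong\mathcal H\cong(\delta,e)$ for some $e\in k^\times$. The common slot lemma \cite[Chapter III]{La} gives $g\in k^\times$ with $\mathcal H\cong(d,g)\cong(\delta,g)$. Then $(d\delta,g)$ splits, so $g$ is the norm of some $f\in F_0$, and $\mathcal H_f\cong\mathcal H$. This proves the claim.

\smallskip
\emph{Step 3: a ternary form.}
Put $v=Y/T$, so that $k=\Q(v)$ and $\mathcal H\cong(-3,v)$. The field $k(\sqrt\delta)$ splits $\mathcal H$ if and only if $\delta$ is the square of a pure quaternion. Equivalently, $-3\delta$ is represented over $k$ by the form
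$$q(\xi)=\xi_0^2-v(\xi_1^2+3\xi_2^2).$$
A direct computation gives $-3\delta=T^2(1-v)^{-2}G$, where
$$G=1-(6+36n)v+(9+36n)v^2-4v^3 .$$
So the condition is that $q$ represents $G$. Leading terms cannot cancel in $q$, and therefore
\begin{equation}\label{degree}
\deg q(\xi)=\max\{2\deg\xi_0,\ 1+2\deg\xi_1,\ 1+2\deg\xi_2\}.
\end{equation}

If $q$ represents $G$ over $\Q(v)$, then it does so over $\Q[v]$, by the descent of Cassels \cite{Ca}. In detail, let $q(\xi)=G$, and let $b$ be a common denominator of the coordinates of $\xi$. Write $\xi=\eta+\rho$, where $\eta$ is polynomial and the coordinates of $\rho$ have negative degree. Suppose that $\rho\neq0$. Then $b'=b\,q(\rho)=b\,q(\xi-\eta)$ is a polynomial, and by \eqref{degree} it is nonzero and has smaller degree than $b$. The line through $\eta$ and $\xi$ meets the quadric $q=G$ also at
$$\eta+\frac{q(\eta)-G}{q(\rho)}\,\rho,$$
and $b'$ is a common denominator for this point. By iteration we reach a polynomial solution.

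By \eqref{degree}, the coordinates of a polynomial solution have degree at most one. Up to sign, $\xi_0=1+(\theta-1)v$ with $\theta\in\Q$. Put $e=\theta^2-2\theta-36n$. Then
$$(\xi_0^2-G)/v=4v^2+(e-8)v+(2\theta+4+36n),$$
and this polynomial has discriminant $e^2-16\theta^2$. It has the form $\xi_1^2+3\xi_2^2$ if and only if its discriminant is $-3$ times a square. In conclusion, $\Theta_n$ is a link polynomial if and only if
\begin{equation}\label{torsor}
(\theta^2-2\theta-36n)^2+3\sigma^2=16\theta^2
\end{equation}
has a rational solution $(\theta,\sigma)$.

\smallskip
\emph{Step 4: the quartic.}
If $n=0$, both \eqref{quartic} and \eqref{torsor} have solutions. If $n\neq0$, a solution of \eqref{torsor} has $\theta\neq0$. The equation then says that $e/(2\theta)$ is the trace of an element of norm one in $\Q(\omega)$. By Hilbert's Theorem 90, these elements are the quotients $\alpha/\bar\alpha$ with $\alpha=r\omega+s\bar\omega$ and $(r,s)\in\Z^2\smallsetminus\{(0,0)\}$. Their traces are the numbers $3u-1$, with
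\begin{equation}\label{u}
u=\frac{rs}{r^2-rs+s^2}.
\end{equation}
The equation $e=2\theta(3u-1)$ reads $\theta^2-6u\theta-36n=0$. It has a rational root if and only if $u^2+4n$ is a square, and this is \eqref{quartic}.
\end{proof}

For $n\neq0$, equation \eqref{quartic} defines a smooth curve of genus one. It has real points exactly when $n>0$. It has rational points, for instance, when $n=j^2$ or $n=j(j+1)$.

\begin{prop}\label{hasse}
\leavevmode
\begin{itemize}
\item[1)] For every $n$ and every prime $p$, equation \eqref{quartic} has a nonzero $p$-adic solution. Moreover, for every $N\geq1$ there are arbitrarily large $n'\equiv n \bmod N$ such that $\Theta_{n'}$ is a link polynomial.
\item[2)] If $n$ is a prime and $n\equiv19 \bmod 25$, then $\Theta_n$ is not a link polynomial.
\end{itemize}
\end{prop}

\begin{proof}
1) Put $W=r^2-rs+s^2$. If
\begin{equation}\label{integral}
n=jrs+j^2W^2,
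\end{equation}
then $z=rs+2jW^2$ solves \eqref{quartic}. We show that \eqref{integral} has a solution in the $p$-adic integers with $(r,s)\neq(0,0)$.

For $p=2$ and $n$ even, take $r=s=1$ and solve for $j$ by Hensel's lemma. For $p=2$ and $n$ odd, take $j=r=1$ and solve for $s$. If $p=3$ or $p\equiv1 \bmod 3$, choose units $r,s$ with $p\mid W$ and solve for $j$.

For the remaining primes, $2W$ is a unit whenever $(r,s)$ is primitive. So it is enough to find a $p$-adic point on \eqref{quartic} and to put $j=(z-rs)/(2W^2)$. If $p\mid n$, take $r=s=1$. Otherwise, over the algebraic closure of $\mathbb F_p$, the quartic is the product of the coprime forms $rs\pm\kappa W$, where $\kappa^2=-4n$. Their discriminants $(1\pm\kappa)(1\mp3\kappa)$ do not both vanish. Hence the reduced curve is either smooth of genus one, or geometrically irreducible and rational with one node. In both cases it has a smooth point over $\mathbb F_p$, and this point lifts.

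By the Chinese remainder theorem, \eqref{integral} holds modulo $N$ for some integers $j,r,s$. We may take $(r,s)\neq(0,0)$ and $j$ arbitrarily large. Then Theorem~\ref{curves} applies to $n'=jrs+j^2W^2$.

2) Suppose that $u^2+4n$ is a square, with $u$ as in \eqref{u}. Then $u=t-n/t$ for a nonzero rational number $t=P/Q$, written in lowest terms. Since $(1-u)(1+3u)=(r^2-s^2)^2/W^2$, the product of
$$f_1=nQ^2+PQ-P^2\qquad\text{and}\qquad f_2=3P^2+PQ-3nQ^2$$
is a square. Neither factor is zero, because their discriminants $4n+1\equiv2 \bmod 5$ and $36n+1\equiv10 \bmod 25$ are not squares.

The number $f_1$ is odd and $3f_1+f_2=4PQ$, so $n$ is the only prime that can divide both factors. Hence $f_2=\kappa w^2$, with $w\in\Z$ and $\kappa\in\{\pm1,\pm n\}$. In particular $\kappa\equiv\pm1 \bmod 5$. Now
$$12\kappa w^2=(6P+Q)^2-(36n+1)Q^2 .$$
Since $\pm2$ is not a square modulo $5$, both $w$ and $6P+Q$ are divisible by $5$. Then $25$ divides $(36n+1)Q^2$. So $5$ divides $Q$, and hence also $P$. This is a contradiction.
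\end{proof}

Thus $\Theta_{19}$ is not a link polynomial, although modulo every integer it is congruent to a link polynomial of the same degrees.

\begin{cor}
Link polynomials of degree at most $2$ in $x$ and at most $4$ in $y$ are not characterized by any finite Boolean combination of congruences and polynomial inequalities in their coefficients.
\end{cor}

\begin{proof}
On the family $xy^2\Theta_n$, such a condition is periodic in $n$ for large $n$. If it holds for all link polynomials, then by Proposition~\ref{hasse}(1) it holds for all large $n$. By Dirichlet's theorem there are infinitely many primes congruent to $19$ modulo $25$, and Proposition~\ref{hasse}(2) applies to all of them.
\end{proof}

\begin{oss}\label{more}
Let $\mu\geq3$, and regard $(y-1)^{\mu-2}\Theta_n(x,y)$ as a polynomial in $\mu$ variables. It is the Alexander polynomial of a link with $\mu$ components if and only if $\Theta_n$ is a link polynomial.

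Indeed, adding a meridian of the second component multiplies the polynomial by $y-1$. Conversely, by \cite{To}, setting the last variable equal to $1$ gives the polynomial of the sublink multiplied by $t-1$, for some monomial $t$. Since $\Theta_n$ is irreducible and $\Theta_n(1,1)\neq0$, this forces $t-1\doteq y-1$, and we conclude by induction on $\mu$.
\end{oss}

The passage from a ternary form over a rational function field to points on an elliptic curve, used in Steps 3 and 4, is in the spirit of the work of Cassels, Ellison and Pfister \cite{CEP} on sums of three squares.

\end{document}
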